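\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\rd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathscr G}
\newcommand{\PP}{\mathscr P_N}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bu}{\mathrm b}
\newcommand{\ed}{\mathrm e}
\newcommand{\Gin}{\mathrm{Gin}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\OO}{O}
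\DeclareMathOperator{\oo}{o}

\title{Uniform Fisher-Hartwig asymptotics for random normal matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the joint moments of the modulus of the characteristic polynomial of a random normal matrix, for complex exponents in the whole range of integrability and for arbitrary positions of the singularities.
(i) The formula of Bourgade, Dubach, Hartung and Keles holds for all $\re\gamma_j>-2$, as soon as the singularities are many interparticle distances away from each other and from the edge.
(ii) When singularities merge or cross the edge, the formula acquires local factors which do not depend on the potential.
(iii) For one singularity at the edge, this factor is a Painlev\'e IV tau function, as predicted by Dea\~no and Simm.
\end{abstract}

\tableofcontents

\section{Introduction}

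The eigenvalues $z_1,\dots,z_N$ of a random normal matrix $M$ with potential $V$ have joint density proportional to $\prod_{j<k}|z_j-z_k|^2\prod_i e^{-NV(z_i)}$. For $V(z)=|z|^2$ this is also the eigenvalue law of the complex Ginibre matrix $G$ with entries of variance $1/N$. We study
\[
Z_N=\E\Big[e^{\tr f}\prod_{j=1}^m|\det(M-\zeta_j)|^{\gamma_j}\Big],\qquad \tr f=\sum_{i=1}^Nf(z_i).
\]
By Andr\'eief's identity, $Z_N$ is a ratio of moment determinants $\det(\int z^j\bar z^k\rd\mu)_{0\le j,k<N}$, and the measure in the numerator has a root singularity at each $\zeta_j$. For measures on the unit circle, the asymptotics of such determinants are known for complex exponents, and also when singularities collide. This paper gives planar versions of both results. Write
\[
B(\gamma)=\frac{(2\pi)^{\gamma/4}}{{\rm G}(1+\gamma/2)},
\]
where ${\rm G}$ is the Barnes function. For the Ginibre matrix, two special cases read as follows.

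\begin{theorem*}
Let $\re\gamma_j>-2$. If the $\zeta_j$ lie in the unit disc, at distances $\gg N^{-1/2}$ from each other and from the unit circle, then
\[
\E\prod_{j=1}^m|\det(G-\zeta_j)|^{\gamma_j}\sim\prod_{j=1}^m e^{\frac{\gamma_j}2N(|\zeta_j|^2-1)}N^{\frac{\gamma_j^2}8}B(\gamma_j)\prod_{j<k}|\zeta_j-\zeta_k|^{-\frac{\gamma_j\gamma_k}2}.
\]
If $\re\gamma>-2$ and $\zeta=1+x/\sqrt N$ with $x$ fixed, then
\[
\E|\det(G-\zeta)|^{\gamma}=e^{\frac{\gamma}2N(|\zeta|^2-1)}N^{\frac{\gamma^2}8}B(\gamma)\big(\tau_{\gamma/2}(-2\re x)+\oo(1)\big),
\]
where $\tau_{\alpha}$ is the Painlev\'e IV tau function of Theorem \ref{thm:edge}.
\end{theorem*}

\subsection{Fisher-Hartwig asymptotics}

For Toeplitz determinants, root singularities were treated by Widom \cite{Wid}, and general Fisher-Hartwig singularities by Deift, Its and Krasovsky \cite{DIK}. Claeys and Krasovsky \cite{CK} described the collision of two singularities, and Fahs \cite{Fahs} obtained the asymptotics up to a bounded factor, uniformly in the positions.

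In the plane, the case $m=0$ is due to Rider and Vir\'ag \cite{RV} for the Ginibre ensemble and to Ameur, Hedenmalm and Makarov \cite{AHM15} for general $V$. Webb and Wong \cite{WW} treated one singularity in the bulk of the Ginibre ensemble, with $\re\gamma>-2$ and $f=0$. The closest earlier result is the theorem of Bourgade, Dubach, Hartung and Keles \cite[Theorem 1.1]{BDHK}. It covers general $V$, real $f$, exponents $\gamma_j\ge0$, and points of the droplet at distance at least $N^{-1/2+\kappa}$ from each other and from the edge. These authors note that their proof reaches a complex neighbourhood of $[0,C]$, and they expect the formula to hold for all $\re\gamma_j>-2$. Cipolloni and Landon \cite{CL} have since proved an analogous formula for i.i.d.\ matrices, for mesoscopically separated bulk points and exponents with $\re\gamma_j\ge0$ and small imaginary parts.

We make the same assumptions on $V$ as \cite{BDHK}; see Subsection \ref{sub:ass}. Let $\mu_V$ be the equilibrium measure and $S$ its support, the droplet. For a function $g$, let $g^S$ equal $g$ on $S$ and equal the bounded harmonic extension of $g|_{\partial S}$ off $S$. Put
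\[
L=\log\frac{\Delta V}4,\qquad \fs=\log{\rm cap}(S),\qquad U(\zeta)=\int\log|z-\zeta|\,\rd\mu_V(z),
\]
\[
\GG(g)=N\int g\,\rd\mu_V+\frac1{8\pi}\int_\C\Big(\nabla g^S\cdot\nabla g^S+\big(\mathbf 1_S+L^S-L^S(\infty)\big)\Delta g\Big)\rd m,
\]
where $\rd m$ is Lebesgue measure and the dot product is bilinear. The class $\mathscr S_{A,\kappa}$ of test functions is defined in Subsection \ref{sub:not}. It contains the real mesoscopic functions of \cite{BDHK} and, for $A$ large, any fixed complex $\mathscr C^5$ function of compact support. Throughout, $m\in\mathbb N$, $A\ge2$ and $\kappa\in(0,1/4]$ are fixed.

\begin{theorem}[Complex exponents]\label{thm:sep}
There are $c,\fd_0>0$ such that, uniformly in $f\in\mathscr S_{A,\kappa}$, in $\gamma_j\in\C$ with $|\gamma_j|\le A$ and $\re\gamma_j\ge-2+1/A$, and in $\zeta_j\in S$ with
\[
\fd:=\sqrt N\min\Big(\min_j\dist(\zeta_j,\partial S),\ \min_{j<k}|\zeta_j-\zeta_k|\Big)\ge\fd_0,
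\]
we have
\begin{multline*}
Z_N=e^{\GG(f)}\prod_{j=1}^m e^{\gamma_jNU(\zeta_j)+\frac{\gamma_j}2(f^S(\infty)-f(\zeta_j))+\frac{\gamma_j}4(L(\zeta_j)-L^S(\infty))+\frac{\gamma_j^2}8(L(\zeta_j)+2\fs)}N^{\frac{\gamma_j^2}8}B(\gamma_j)\\
\times\prod_{j<k}\Big(\frac{e^{\fs}}{|\zeta_j-\zeta_k|}\Big)^{\frac{\gamma_j\gamma_k}2}\big(1+\OO(\fd^{-c})\big).
\end{multline*}
\end{theorem}

The range of exponents is optimal, since the integral diverges for $\re\gamma_j\le-2$. The condition $\fd\to\infty$ cannot be dropped either, by Subsection \ref{sub:pain}.

We now let the $\zeta_j$ be arbitrary. Put $\ell=N^{-1/2}$ and $d(z)=\dist(z,S)$. We call $(\gamma,\zeta)$ \emph{$A$-admissible} if $|\gamma_j|,|\zeta_j|\le A$ and
\begin{equation}\label{eq:adm}
\sum_{j\in J}\re\gamma_j\ge-2+\frac1A\quad\text{whenever }\{\zeta_j:j\in J\}\text{ has diameter at most }\ell/A.
\end{equation}
This condition keeps the weight uniformly integrable during collisions.

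The \emph{microscopic coordinate} at $a\in S$ is $x=(z-a)/(n_a\ell_a)$. Here $\ell_a=\ell e^{-L(a)/2}$, and $n_a\in\C$ is the outer unit normal if $a\in\partial S$ and is $1$ otherwise. A \emph{$(\kappa,\eps)$-grouping} is a partition $\{1,\dots,m\}=J_0\cup J_1\cup\dots\cup J_n$, with $J_0$ possibly empty, together with centres $a_1,\dots,a_n\in S$. With $\delta=N^{-1/2+\kappa}$, we require the following.
\begin{itemize}
\item $d(\zeta_j)\ge\delta$ for $j\in J_0$, and $|a_i-a_{i'}|\ge\delta$ for $i\ne i'$.
\item Either $a_i\in\partial S$ (edge type, $\star_i=\ed$) or $\dist(a_i,\partial S)\ge\delta$ (bulk type, $\star_i=\bu$).
\item For $j\in J_i$ and $i\ge1$, the microscopic coordinate $x_j$ of $\zeta_j$ at $a_i$ satisfies $|x_j|\le N^\eps$.
\end{itemize}
Every configuration has a grouping to which the next theorem applies, with $\kappa$ taken from a finite list (Lemma \ref{lem:pigeon}).

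Let $\Phi$ map $\C\setminus S$ conformally onto $\{|w|>1\}$, fixing $\infty$, and set $|\Phi|=1$ on $S$. Define
\begin{equation}\label{eq:T}
T(\xi,\eta)=\fs+\log\frac{|\Phi(\xi)||\Phi(\eta)|}{|\xi-\eta|}+\mathbf 1_{\xi,\eta\notin S}\log\bigg|\frac{\Phi(\xi)-\Phi(\eta)}{\Phi(\xi)\overline{\Phi(\eta)}-1}\bigg|,
\end{equation}
extended by continuity to $\xi=\eta\notin S$. Let $T_{jk}=\fs-\log\ell_{a_i}$ if $j,k\in J_i$ for some $i\ge1$, and $T_{jk}=T(\zeta_j,\zeta_k)$ otherwise. The global factor is $e^{\mathscr M}$, where
\[
\mathscr M=\GG(f)+\sum_j\gamma_j\Big(NU(\zeta_j)+\frac{f^S(\infty)-f^S(\zeta_j)}2+\frac{L^S(\zeta_j)-L^S(\infty)}4\Big)+\frac14\sum_{j,k}\gamma_j\gamma_kT_{jk}.
\]
The local factors are defined through the Ginibre ensemble. With $a_\bu=0$, $a_\ed=1$, $\zeta_j=a_\star+x_j/\sqrt N$ and $U$ the potential of the circular law, set
\begin{equation}\label{eq:Psi}
\Psi_\star(\gamma;x)=\lim_{N\to\infty}N^{-\frac18(\sum_j\gamma_j)^2}e^{-N\sum_j\gamma_jU(\zeta_j)}\,\E\prod_j|\det(G-\zeta_j)|^{\gamma_j}.
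\end{equation}
Their size is measured by
\[
\Theta_\star(\gamma;x)=\prod_{j,k}\big(1+|x_j-x_k|+\mathbf 1_{\star=\ed}\min(\re x_j,\re x_k)_+\big)^{-\re(\gamma_j\gamma_k)/4}.
\]

\begin{theorem}[Arbitrary positions]\label{thm:main}
The limits \eqref{eq:Psi} exist for admissible data, locally uniformly in $\gamma$. There are $c,\eps,C>0$ such that, uniformly in $f\in\mathscr S_{A,\kappa}$ and in $A$-admissible $(\gamma,\zeta)$ with a $(\kappa,\eps)$-grouping,
\[
Z_N=e^{\mathscr M}\Big(\prod_{i=1}^n\Psi_i+\OO\Big(N^{-c}\prod_{i=1}^n\Theta_i\Big)\Big),
\]
where $\Psi_i=\Psi_{\star_i}(\gamma_{J_i};x_{J_i})$ and $\Theta_i=\Theta_{\star_i}(\gamma_{J_i};x_{J_i})$. Moreover $|\Psi_i|\le C\Theta_i$, and $\Psi_i\ge\Theta_i/C$ for real exponents.
\end{theorem}

The error is additive because the $\Psi_i$ may vanish for complex exponents. As a consequence we obtain a planar analogue of \cite{Fahs}.

\begin{corollary}[Uniform bounds]\label{cor:unif}
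For large $N$, all $f\in\mathscr S_{A,\kappa}$ and all $A$-admissible $(\gamma,\zeta)$,
\[
|Z_N|\le C\Big|e^{\GG(f)+\sum_j\gamma_j\left(NU(\zeta_j)+\frac12(f^S(\infty)-f^S(\zeta_j))\right)}\Big|\prod_{j,k}\big(\ell+|\zeta_j-\zeta_k|+\min(d(\zeta_j),d(\zeta_k))\big)^{-\frac{\re(\gamma_j\gamma_k)}4}.
\]
For real $f$ and $\gamma$, the reverse inequality holds with $1/C$ in place of $C$.
\end{corollary}

\subsection{Painlev\'e transcendents}\label{sub:pain}

Dea\~no and Simm \cite[Theorem 1.3]{DS} found the edge asymptotics of $\E|\det(G-\zeta)|^{2k}$ for $k\in\mathbb N$, in terms of the largest eigenvalue of a $k\times k$ GUE matrix. They predicted that a Painlev\'e IV description persists for all $\re\gamma>-2$, and suggested that it extends to other potentials. Related orthogonal polynomials were analysed in \cite{BEG}. Theorem \ref{thm:main} and the next result confirm both predictions. With ${\rm D}_\alpha$ the parabolic cylinder function, let
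\[
K_\alpha(p,q)=\frac1{\sqrt{2\pi}\,\Gamma(\alpha)}\int_0^\infty e^{-\frac{(p+u)^2}4}{\rm D}_\alpha(p+u)\,e^{\frac{(q+u)^2}4}{\rm D}_{\alpha-1}(q+u)\,\rd u.
\]
Let $\tau_\alpha(s)=\det(1-K_\alpha)_{L^2(s,\infty)}$, defined by its Fredholm series. For $\alpha\in\mathbb N$, integration by parts turns $K_\alpha$ into the Hermite kernel, so $\tau_\alpha$ is the GUE distribution function of \cite{DS}.

\begin{theorem}[One singularity at the edge]\label{thm:edge}
For $\re\gamma>-2$, $\alpha=\gamma/2$ and $x\in\C$,
\[
\Psi_\ed(\gamma;x)=B(\gamma)\,e^{\gamma(\re x)_+^2}\,\tau_\alpha(-2\re x).
\]
The function $h=\tau_\alpha'/\tau_\alpha$ solves the $\sigma$-form of Painlev\'e IV,
\begin{equation}\label{eq:PIV}
(h'')^2+4(h')^2(h'+\alpha)=(sh'-h)^2.
\end{equation}
\end{theorem}

\begin{remark}[Merging in the bulk]
For integers $k_1\ge k_2\ge1$, \cite[Theorem 1.5]{DS} says that
\[
\Psi_\bu(2k_1,2k_2;x_1,x_2)=B(2k_1)B(2k_2)\,|x_1-x_2|^{-2k_1k_2}\,\mathbb P\big(\lambda_{\max}<|x_1-x_2|^2\big),
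\]
where $\lambda_{\max}$ is the top eigenvalue of a $k_2\times k_2$ LUE matrix with $k_1$ degrees of freedom. By Theorem \ref{thm:main}, this Painlev\'e V transition occurs for general $V$ and $f$, as suggested in \cite{BDHK}. A fractional version for the Ginibre ensemble, by Lee and Yang, is announced in \cite{BDHK}. We do not find closed forms for $\Psi_\star$ when several singularities with general exponents merge.
\end{remark}

\begin{remark}[Rates]
Our exponents $c$ are small and not explicit. In the range covered by \cite{BDHK}, we do not improve their error $N^{-\kappa/10}$.
\end{remark}

\subsection{Outline}

From \cite{BDHK} we use one result, the Szeg\H o theorem for smooth real mesoscopic test functions (Theorem \ref{thm:szego}). We also follow the scheme of \cite{BF,BDHK}: smooth the logarithms, compare their local parts with the Ginibre ensemble, and evaluate one singularity at the origin. The proof has three further steps.
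\begin{enumerate}
\item A comparison of one-point functions under singular tilts, valid up to the edge and with a polynomial rate (Proposition \ref{prop:comp}), settles real exponents. It replaces the decoupling argument and the singular Ward identities of \cite{BDHK}. It rests on H\"ormander's estimate, whose use for polynomial kernels goes back to \cite{Ber,AHM10}. Edge universality without singularities is due to Hedenmalm and Wennman \cite{HW}, and our argument is close in spirit to the direct approach of Cronvall and Wennman \cite{CW}.
\item Applying this comparison to Ginibre matrices of auxiliary size splits any group into simpler ones. This gives uniform bounds and the error $\fd^{-c}$.
\item For complex exponents, $|Z_N|$ is smaller by a power of $N$ than the moment with exponents $\re\gamma_j$, so probabilistic error bounds no longer suffice. We show that, once the logarithms are smoothed at a large multiple of the microscopic scale, the moment has no zeros (Lemma \ref{lem:zero}). Classical function theory then carries the real asymptotics to all complex exponents.
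\end{enumerate}
Sections \ref{sec:non} and \ref{sec:sing} prove Theorems \ref{thm:sep} and \ref{thm:main}, using the estimates of the two appendices. Section \ref{sec:edge} proves Theorem \ref{thm:edge}.

\subsection{Assumptions on the potential}\label{sub:ass}

We assume (A1)--(A4) of \cite{BDHK}. Thus $V\in\mathscr C^2(\C)$, both $V$ and $\nabla V$ grow at most polynomially, and $\liminf_{z\to\infty}V(z)/\log|z|>2$. The droplet $S$ is bounded by a real-analytic Jordan curve, $V$ is real-analytic near $S$, and $\Delta V>0$ on $S$. Finally, $S=\{V=\check V\}$, where $\check V\le V$ is the solution of the obstacle problem.

We use the following standard facts \cite{AHM15,HW}. The function $\check V$ is $\mathscr C^{1,1}$, with $\Delta\check V=\mathbf 1_S\Delta V$ and $\check V=2\log|z|+\OO(1)$ at infinity. Near $a\in\partial S$,
\begin{equation}\label{eq:obst}
(V-\check V)(z)=\tfrac12\Delta V(a)\,d(z)^2+\OO(|z-a|^3).
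\end{equation}
Also $V-\check V\ge cd^2$ where $d\le1$, and $V-\check V\ge c\log(2+|z|)$ where $d\ge1$.

\subsection{Notations and conventions}\label{sub:not}

Constants $c,C>0$ may change from line to line and depend on the fixed parameters. We always take $N$ large.

\paragraph{Function classes.} A \emph{bump of scale $\rho$} is a real $\mathscr C^5$ function $g$, supported in a disc of radius $\rho$, with $\|\nabla^kg\|_\infty\le\rho^{-k}$ for $0\le k\le5$. We write $f\in\mathscr S_{A,\kappa}$ if $\re f$ is a sum of at most $A\log N$ bumps and $\im f$ is a sum of at most $A$ bumps, all with scales in $[N^{-1/2+\kappa},1]$. A real function $g$ is \emph{$\eta$-slow} if $g$ and $g^S$ are $\eta\sqrt N$-Lipschitz and $|g(z)|\le C\log(N(2+|z|))$. It is \emph{slow} if it is $\eta_0$-slow, with $\eta_0$ from Lemma \ref{lem:hor}.

\paragraph{Log-regularization.} Fix a smooth radial probability density $\varphi$ supported in the unit disc, and let $\varphi_\rho=\rho^{-2}\varphi(\cdot/\rho)$. Put $\log^\zeta=\log|\cdot-\zeta|$, $\log_\rho=\log^0*\varphi_\rho$ and $\log_\rho^\zeta=\log_\rho(\cdot-\zeta)$. Then $\log_\rho^\zeta=\log^\zeta$ outside ${\rm B}(\zeta,\rho)$. Given a grouping, let $\ell_j=\ell_{a_i}$ for $j\in J_i$ with $i\geq1$, and $\ell_j=\ell$ for $j\in J_0$. Set
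\[
F=F_0=f+\sum_j\gamma_j\log^{\zeta_j},\qquad F_r=f+\sum_j\gamma_j\log^{\zeta_j}_{r\ell_j}\quad(r>0),
\]
so that $Z_N=\E e^{\tr F}$.

\paragraph{Biased measures.} Let $\PP$ be the space of polynomials of degree less than $N$. For real $g$, let $\|W\|_g^2=\int|W|^2e^{g-NV}\rd m$. The ensemble biased by $e^{\tr g}$ has one-point function
\[
\rho_g(z)=e^{g(z)-NV(z)}\sup_{p\in\PP}\frac{|p(z)|^2}{\|p\|_g^2}.
\]
For real $g$ and $w$, differentiation in $t$ gives
\begin{equation}\label{eq:interp}
\log\E e^{\tr(g+w)}-\log\E e^{\tr g}=\int_0^1\!\!\int w\,\rho_{g+tw}\,\rd m\,\rd t.
\end{equation}
We write $g^\flat(z)$ for the mean of $g$ over ${\rm B}(z,\ell)$.

\section{Preliminaries on nonsingular potentials}\label{sec:non}

\subsection{Fluctuations}

\begin{theorem}[{\cite[Proposition 2.7]{BDHK}}]\label{thm:szego}
For any $A,\kappa$ there is $c>0$ such that, uniformly in real $g\in\mathscr S_{A,\kappa}$,\footnote{The scale-dependent norm is printed in \cite{BDHK} with the weights $\epsilon^{-k}$. It is used there, as here, with the weights $\epsilon^{k}$.}
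\[
\log\E e^{\tr g}=\GG(g)+\OO(N^{-c}).
\]
\end{theorem}

We shall apply $\GG$ to smooth functions of logarithmic growth whose Laplacian has compact support. By Green's formula, $\GG(g)$ depends only on $g$ near $S$.

Let $H_\bu=\C$ and $H_\ed=\{\re x\le0\}$. Let $T_\star(x,y)=-\log|x-y|$ if $x$ or $y$ lies in $H_\star$, and $T_\star(x,y)=-\log|x+\bar y|$ otherwise. Define
\[
\fg_r(\star,\gamma,x)=\sum_j\gamma_j\int_{H_\star}\Big(\frac{\log_r-\log^0}\pi+\frac{\varphi_r}4\Big)(y-x_j)\,\rd m(y)+\frac14\sum_{j,k}\gamma_j\gamma_k\big(T_\star*(\varphi_r\otimes\varphi_r)\big)(x_j,x_k).
\]
Since $|x+\bar y|^2=|x-y|^2+4\re x\re y$, for fixed $r$ we have, uniformly in $x$,
\begin{equation}\label{eq:gTheta}
\re\fg_r(\star,\gamma,x)=\log\Theta_\star(\gamma;x)+\OO(1).
\end{equation}

\begin{lemma}\label{lem:gauss}
Let $\eps\le\beta\le\kappa/100$ and $1\le r\le N^\beta$. For a $(\kappa,\eps)$-grouping,
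\[
\GG(F_r)=\mathscr M+\sum_{i=1}^n\fg_r(\star_i,\gamma_{J_i},x_{J_i})+\OO(N^{-\kappa/4}).
\]
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle_j$ denote the average against $\varphi_{r\ell_j}(\cdot-\zeta_j)$, and $\langle\cdot\rangle_{jk}$ the double average. By \eqref{eq:green}, \eqref{eq:Tharm} and $\Delta\log_\rho=2\pi\varphi_\rho$,
\begin{equation}\label{eq:exact}
\GG(F_r)=\GG(f)+\sum_j\gamma_j\Big\langle NU+\frac{\mathbf 1_S+L^S-L^S(\infty)}4+\frac{f^S(\infty)-f^S}2\Big\rangle_j+\frac14\sum_{j,k}\gamma_j\gamma_k\langle T\rangle_{jk}.
\end{equation}
By Lemma \ref{lem:harm}, replacing $\langle f^S\rangle_j$ and $\langle L^S\rangle_j$ by the values at $\zeta_j$ costs $\OO(N^{\beta-\kappa}\log N)$. For $j\in J_0$ we have $\langle U\rangle_j=U(\zeta_j)$ and $\langle\mathbf 1_S\rangle_j=0$.

For $j\in J_i$ with $i\ge1$, use the microscopic coordinate at $a=a_i$. On $|x|\le2N^\beta$, the droplet agrees with $H_{\star_i}$ outside a strip of width $\OO(\ell N^{2\beta})$, and $N\rd\mu_V=\pi^{-1}(1+\OO(\ell N^\beta))\rd m(x)$ on the droplet. Hence $\langle NU+\frac14\mathbf 1_S\rangle_j-NU(\zeta_j)$ equals the $j$th integral in $\fg_r$, up to $\OO(\ell N^{3\beta}\log N)$.

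If $j$ and $k$ do not lie in a common $J_i$ with $i\ge1$, then \eqref{eq:Tbound} gives $\langle T\rangle_{jk}=T_{jk}+\OO(N^{\beta-\kappa})$. Suppose they do, and let $x,y$ be the coordinates of $\xi,\eta$. We claim that
\[
T(\xi,\eta)=\fs-\log\ell_a+T_{\star_i}(x,y)+\OO(N^{2\beta-1/4}).
\]
For bulk groups this is exact. For edge groups it holds when $|\re x|,|\re y|\ge N^{-1/4}$, by inserting $\Phi(\xi)=\Phi(a)(1+|\Phi'(a)|\ell_ax+\OO(\ell^2N^{2\beta}))$ in \eqref{eq:T}. The remaining set has mass $\OO(N^{-1/4})$, and both sides are $\OO(\log N+|\log|x-y||)$. By Cauchy-Schwarz it contributes $\OO(N^{-1/8}\log N)$.
\end{proof}

\subsection{Absence of zeros}

Let $u,v$ be real, and let $\Pi$ be the orthogonal projection onto $\PP$ for $\|\cdot\|_u$. Let $\mathcal T p=\Pi(e^{\ii v}p)$ for $p\in\PP$. Andr\'eief's identity gives
\[
\E e^{\tr(u+\ii v)}=\E e^{\tr u}\,\det\mathcal T.
\]

\begin{lemma}\label{lem:zero}
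For each $b>0$ there is $\eta>0$ with the following property. Suppose $u$ and $v$ are $\eta$-slow, and $v^S=\im H$ off $S$ for a holomorphic $H$ with $|\re H|\le b$. Then $\mathcal T$ is invertible and $\|\mathcal T^{-1}\|\le4e^{2b}$.
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $V$. Off $S$ we have $|H'|=|\nabla v^S|\le\eta\sqrt N$. So $\re H$ extends to a $C\eta\sqrt N$-Lipschitz function on $\C$, still bounded by $b$. Set $H=\re H+\ii v^S$ on all of $\C$. Then $\bar\partial H$ is supported in $S$ and is at most $C\eta\sqrt N$.

Let $p\in\PP$ with $\|p\|_u=1$. By Lemma \ref{lem:hor}(i), some $q\in\PP$ satisfies $\|e^Hp-q\|_u\le C\eta e^b$. Since $|v-v^S|\le2\eta d/\ell$, Lemma \ref{lem:hor}(ii) gives
\[
\re\langle e^{\ii v}p,e^Hp\rangle_u=\int e^{\re H}\cos(v-v^S)\,|p|^2e^{u-NV}\rd m\ge e^{-b}-C\eta e^b.
\]
For $\eta$ small, it follows that $|\langle\mathcal Tp,q\rangle_u|\ge e^{-b}/2$ and $\|q\|_u\le2e^b$. Hence $\|\mathcal Tp\|_u\ge e^{-2b}/4$.
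\end{proof}

\section{Singular potentials}\label{sec:sing}

Fix a constant $R\ge1$, to be taken large in Subsection \ref{sub:complex}, and set
\[
Q_N=Z_N\,e^{-\GG(F_R)}.
\]
Let $Q_N^\Gin(\star,\gamma,x)$ be this ratio for $V=|z|^2$, $f=0$ and $\zeta_j=a_\star+x_j/\sqrt N$. For this potential $\ell_j=\ell$, so the ratio does not depend on the grouping. We call $(\gamma,x)$ $A$-admissible if $|\gamma_j|\le A$ and \eqref{eq:adm} holds for these $\zeta_j$. Passing from $V$ to the Ginibre ensemble changes $A$ by a factor depending only on $V$. Passing from one Ginibre ensemble to another does not change it.

\subsection{Regularizing log-singularities}

Let $\omega(z)=\min\big(1,\min_j|z-\zeta_j|/\ell\big)^{-2+1/A}$.

\begin{lemma}\label{lem:reg}
For real admissible data and $0\le r\le R$, we have $e^{F_r-F_r^\flat}\le C\omega$. For $0<r\le R$,
\[
|\log\E e^{\tr F}-\log\E e^{\tr F_r}|\le Cr^c.
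\]
\end{lemma}

\begin{proof}
We have $e^{F_r-F_r^\flat}(z)\asymp\prod_jt_j^{\gamma_j}$, where $t_j=\min(1,\max(r,|z-\zeta_j|/\ell))$. Relabel so that $t_1\le\dots\le t_m\le t_{m+1}:=1$. Then
\[
\prod_jt_j^{\gamma_j}=\prod_k(t_k/t_{k+1})^{\gamma_1+\dots+\gamma_k}.
\]
If $t_k<1/(2A)$, the $k$th exponent is at least $-2+1/A$ by \eqref{eq:adm}. Otherwise the $k$th factor is of order one. So the product is at most $Ct_1^{-2+1/A}\le C\omega(z)$.

By convexity and \eqref{eq:rho}, $\rho_{tF+(1-t)F_r}\le CN\omega$ on bounded sets, for $t\in[0,1]$. Also $|F-F_r|\le A\sum_j\mathbf 1_{{\rm B}(\zeta_j,r\ell_j)}\log(2r\ell_j/|z-\zeta_j|)$. Now apply \eqref{eq:interp} and H\"older's inequality, using that $\omega^p$ has bounded mean on discs of radius $\ell$ for some $p>1$.
\end{proof}

\subsection{Comparison for real exponents}

\begin{proposition}\label{prop:real}
There are $c,\eps>0$ such that, for real $f\in\mathscr S_{A,\kappa}$, real $A$-admissible data with a $(\kappa,\eps)$-grouping, and any integers $N_i\in[N,2N]$,
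\begin{equation}\label{eq:finite}
\log Q_N=\sum_{i=1}^n\log Q^\Gin_{N_i}(\star_i,\gamma_{J_i},x_{J_i})+\OO(N^{-c}).
\end{equation}
\end{proposition}

\begin{proof}
Let $\eps=\beta=\kappa/(1000mA)$, $r_0=N^{-\beta}$, $r_1=N^\beta$ and $\Lambda=N^{\kappa/20}$. Let $F^{(i)}_r$ be the analogue of $F_r$ in the Ginibre ensemble of size $N_i$, with $f=0$ and the singularities of the group $J_i$ only.

\emph{First step: the smooth part.} Let $\chi$ be a fixed cutoff, equal to $1$ on a large disc. The dyadic decomposition in the proof of Lemma \ref{lem:harm} shows that $f+\chi(F_{r_1}-f)\in\mathscr S_{C,\beta/2}$. Removing $\chi$ does not change $\GG$. By \eqref{eq:interp} and \eqref{eq:ext}, it changes the logarithm of the moment by $\OO(e^{-cN})$. So Theorem \ref{thm:szego} and Lemma \ref{lem:reg} give
\begin{equation}\label{eq:step1}
\log Z_N=\GG(F_{r_1})+\int_0^1\!\!\int w\rho_{g_t}\,\rd m\,\rd t+\OO(N^{-c}),\qquad w=F_{r_0}-F_{r_1},\quad g_t=F_{r_1}+tw.
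\end{equation}
The same formula holds in each Ginibre ensemble, with functions $w^{(i)}$ and $g_t^{(i)}$.

\emph{Second step: the local part.} The function $F_{r_1}$ is slow by Lemma \ref{lem:harm}, and $|w|\le b\log N$ with $b=3mA\beta$. The part of $w$ due to $J_0$ is supported in $\{d\ge\delta/2\}$, and is negligible by \eqref{eq:ext}. In the microscopic coordinate at $a_i$, the part due to $J_i$ equals $w^{(i)}$ and is supported in $|x|\le2N^\beta$.

On $|x|\le\Lambda^3$, the difference $g_t-g_t^{(i)}$ equals $f+\sum_{k\notin J_i}\gamma_k\log^{\zeta_k}$ plus a constant. Its oscillation there is $\OO(\Lambda^3N^{-\kappa}\log N)$, which is less than $1/\Lambda$. Proposition \ref{prop:comp} therefore gives
\[
\int w\rho_{g_t}\,\rd m=\sum_i\int w^{(i)}\rho^\Gin_{g^{(i)}_t}\,\rd m+\OO\big(N^{2\beta+3b}\Lambda^{-1}\log N\big).
\]
The error is $\OO(N^{-c})$ by the choice of $\beta$.

\emph{Third step: the normalization.} By Lemma \ref{lem:gauss} with $r=r_1$ and $r=R$, the difference $\GG(F_{r_1})-\GG(F_R)$ equals the sum of the corresponding Ginibre differences, up to $\OO(N^{-c})$. Subtracting the Ginibre versions of \eqref{eq:step1} from \eqref{eq:step1} gives \eqref{eq:finite}.
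\end{proof}

Apply the proposition to the Ginibre ensemble itself, with one group. After decreasing $\eps$, we get $\log Q_N^\Gin-\log Q_{N'}^\Gin=\OO(N^{-c})$ for $N\le N'\le2N$ and $\max|x_j|\le N^\eps$. Summing over dyadic sizes shows that $Q=\lim_NQ_N^\Gin$ exists, with a polynomial rate. Thus, for real data,
\begin{equation}\label{eq:real}
\log Q_N=\sum_{i=1}^n\log Q(\star_i,\gamma_{J_i},x_{J_i})+\OO(N^{-c}).
\end{equation}

\subsection{Splitting groups}

Call $(\star,x)$ \emph{centred} if $\star=\bu$ and some $x_j$ is $0$, or if $\star=\ed$ and some $x_j$ is real. Its \emph{complexity} is the number of points, plus one if $\star=\ed$.

\begin{lemma}\label{lem:pigeon}
Fix $\kappa_0\in(0,1/4]$ and a positive function $\eps(\cdot)$. For large $N$, every configuration has a $(\kappa',\eps(\kappa'))$-grouping, where $\kappa'\le\kappa_0$ belongs to a finite list depending only on $\kappa_0$, $\eps(\cdot)$ and $m$. Its groups are centred and satisfy $|x_j|\le N^{\kappa_0}$.
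\end{lemma}

\begin{proof}
Let $\kappa_{p+1}=\frac14\min(\kappa_p,\eps(\kappa_p))$. For some $p\le m^2$, the interval $(N^{2\kappa_{p+1}},N^{2\kappa_p}]$ contains none of the numbers $|\zeta_j-\zeta_k|/\ell$ and $\dist(\zeta_j,\partial S)/\ell$. Being within $\ell N^{2\kappa_{p+1}}$ of each other is then an equivalence relation on the points.

Some classes lie within $\ell N^{2\kappa_{p+1}}$ of $\partial S$. We centre each of them at the boundary point nearest to one of its members. Every other class lies farther than $\ell N^{2\kappa_p}$ from $\partial S$. If it is in $S$ we centre it at one of its members, and otherwise we put it in $J_0$. Take $\kappa'=\kappa_p$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $(\gamma,x)$ be real and $A$-admissible, with $X=\max|x_j|$ large. Then
\[
\log Q(\star,\gamma,x)=\sum_i\log Q(\star_i,\gamma^{(i)},x^{(i)})+\OO(X^{-c})
\]
for some centred $A$-admissible groups formed from disjoint subsets of the points. If $(\star,x)$ is centred, each of these groups has smaller complexity. Consequently $\log Q=\OO(1)$, uniformly over real $A$-admissible data.
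\end{lemma}

\begin{proof}
Let $\eps(\kappa)$ be the exponent for which \eqref{eq:real} holds in the Ginibre ensemble. Put $\eps_0=\eps(1/4)$ and $N=\lceil X^{1/\eps_0}\rceil$. Apply \eqref{eq:real} to $Q_N^\Gin(\star,\gamma,x)$ twice: first with a single group, then with the grouping of Lemma \ref{lem:pigeon} for $\kappa_0=\eps_0/2$. This gives the identity. The new coordinates are at most $2X^{1/2}$ in modulus.

Suppose $(\star,x)$ is centred. If $\star=\bu$, the new groups are of bulk type. None contains all the points, because the diameter of $x$ is at least $X$. If $\star=\ed$, a new edge group containing all the points would place the real point within $2X^{1/2}$ of $0$. This would force $X\le6X^{1/2}$, which is false. So the complexity decreases.

For bounded $X$, we have $\log Q=\log Q_{N_0}^\Gin+\OO(1)$ with $N_0$ fixed. At fixed $N_0$, the moment is bounded above by Lemma \ref{lem:reg} and below by Jensen's inequality. Induction on the complexity bounds $\log Q$ for centred data, and the identity then bounds it in general.
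\end{proof}

\subsection{Complex exponents}\label{sub:complex}

\begin{proposition}\label{prop:complex}
If $R$ is large enough, then $Q=\lim_NQ_N^\Gin$ exists and is uniformly bounded over complex $A$-admissible data. There are $c,\eps>0$ such that, for all $f\in\mathscr S_{A,\kappa}$ and all $A$-admissible data with a $(\kappa,\eps)$-grouping,
\begin{equation}\label{eq:complex}
Q_N=\prod_{i=1}^nQ(\star_i,\gamma_{J_i},x_{J_i})+\OO(N^{-c}).
\end{equation}
\end{proposition}

\begin{proof}
For $t\in\C$, let $F_r(t)=\re F_r+t\im F_r$, and let $Q_N(t)$ be the corresponding ratio. We need its value at $t=\ii$. It is holomorphic in the rectangle
\[
\Omega=\{|\re t|<1/(2mA^2),\ |\im t|<4\}.
\]
On the segment $I=\Omega\cap\mathbb R$ the data are real and $2A$-admissible. We take $\eps$ so that the preceding subsections apply to them. We use the two-constants theorem in the following form. For each compact $K\subset\Omega$ there is $\theta>0$ such that holomorphic functions on $\Omega$ satisfy
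\[
\sup_K|h|\le(\sup_I|h|)^\theta(\sup_\Omega|h|)^{1-\theta}.
\]
We apply it in $\Omega$ and in slightly smaller rectangles.

\emph{First step: no zeros.} By Lemma \ref{lem:harm}, for $t\in\Omega$ the functions $u=\re F_R(t)$ and $v=\im F_R(t)$ are $\eta$-slow with $\eta=C_1(R^{-1}+N^{-\kappa}\log N)$. Moreover $v^S$ has a harmonic conjugate bounded by $b$. Neither $C_1$ nor $b$ depends on $R$. Here we use that $\im f$ consists of boundedly many bumps.

Fix $R$ so large that Lemma \ref{lem:zero} applies. Then $\E e^{\tr F_R(t)}\ne0$ on $\Omega$, and
\[
h(t)=\log\E e^{\tr F_R(t)}-\GG(F_R(t))
\]
is holomorphic on $\Omega$ and real on $I$.

\emph{Second step: the smoothed moment.} On $I$ we have $h=\OO(1)$, by \eqref{eq:real} and Lemmas \ref{lem:reg} and \ref{lem:split}. The function $\GG(F_R(t))$ is a real quadratic polynomial in $t$. Its leading coefficient is $\frac1{8\pi}\int|\nabla(\im F_R)^S|^2\rd m$. This is $\OO(\log N)$: each bump has bounded Dirichlet energy, harmonic extension does not increase that energy, and $\langle T\rangle_{jj}=\OO(\log N)$.

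Since $|\E e^{\tr F_R(t)}|\le\E e^{\tr F_R(\re t)}$, we get $\re h\le C\log N$ on $\Omega$. The Borel-Carath\'eodory inequality gives $|h|\le C\log N$ on a smaller rectangle. The two-constants theorem then gives $|h|\le C(\log N)^{1-\theta}$ on a yet smaller rectangle $\Omega'$, which we may choose to contain $0$ and $\ii$.

\emph{Third step: restoring the singularities.} Let $\Pi$ and $\mathcal T$ correspond to $u$ and $v$, and let $\phi=e^{F(t)-F_R(t)}-1$. Andr\'eief's identity and the bound $|\det(1+K)|\le e^{\|K\|_1}$, with $\|\cdot\|_1$ the trace norm, give
\[
\bigg|\frac{\E e^{\tr F(t)}}{\E e^{\tr F_R(t)}}\bigg|=\big|\det\big(1+\mathcal T^{-1}\Pi\phi e^{\ii v}\Pi\big)\big|\le\exp\Big(\|\mathcal T^{-1}\|\int|\phi|\rho_u\,\rd m\Big).
\]
The function $\phi$ is supported in $m$ discs of radius $\OO(\ell)$. On these discs $\rho_u\le CN$ by \eqref{eq:rho}. Also $F_R(t)-F(t)^\flat=\OO(1)$, so Lemma \ref{lem:reg} gives $|\phi|\le C\omega$, with $2A$ in place of $A$. The right side is therefore $\OO(1)$, and
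\[
|Q_N(t)|\le\exp\big(C(\log N)^{1-\theta}\big)=N^{\oo(1)}\qquad(t\in\Omega').
\]
The Ginibre ratios obey the same bound.

\emph{Fourth step: continuation.} The holomorphic function $Q_N(t)-\prod_iQ^\Gin_{N_i}(\star_i,\gamma_{J_i}(t),x_{J_i})$ is at most $N^{\oo(1)}$ on $\Omega'$. It is $\OO(N^{-c})$ on $I$, by \eqref{eq:finite} and Lemma \ref{lem:split}. By the two-constants theorem it is $\OO(N^{-c'})$ at $t=\ii$. As in the real case, it follows that $Q_N^\Gin$ converges at a polynomial rate. Since each factor is at most $N^{\oo(1)}$, this proves \eqref{eq:complex}.

Finally, repeat the proof of Lemma \ref{lem:split} with \eqref{eq:complex} in place of \eqref{eq:real}. For large $X$, it gives
\begin{equation}\label{eq:csplit}
Q(\star,\gamma,x)=\prod_iQ(\star_i,\gamma^{(i)},x^{(i)})+\OO(X^{-c}),
\end{equation}
with the same decrease of complexity. The same induction shows that $|Q|\le C$.
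\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:unif}]
For the Ginibre ensemble with one group, $e^{-\mathscr M}$ is the normalization in \eqref{eq:Psi}. By Lemma \ref{lem:gauss} and Proposition \ref{prop:complex}, the limit \eqref{eq:Psi} exists, locally uniformly in $\gamma$, and
\begin{equation}\label{eq:PsiQ}
\Psi_\star(\gamma;x)=Q(\star,\gamma,x)\,e^{\fg_R(\star,\gamma,x)}.
\end{equation}
For general $V$, insert \eqref{eq:complex} and Lemma \ref{lem:gauss} in $Z_N=Q_Ne^{\GG(F_R)}$, and use \eqref{eq:gTheta}. The bounds on $\Psi_i$ follow from \eqref{eq:PsiQ}, Proposition \ref{prop:complex} and Lemma \ref{lem:split}.

For the corollary, group the points by Lemma \ref{lem:pigeon}. Then use \eqref{eq:Tbound}, together with $d(\zeta_j)=\ell_{a_i}(\re x_j)_++\OO(\ell)$ in edge groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
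Let $q(\gamma)=Q(\bu,\gamma,0)$ be the value for a single point. Kostlan's theorem \cite{Kos} and the asymptotics of the Barnes function give, for $\re\gamma>-2$,
\begin{equation}\label{eq:kostlan}
\E|\det G|^\gamma=N^{-N\gamma/2}\prod_{j=1}^N\frac{\Gamma(j+\gamma/2)}{\Gamma(j)}\sim e^{-N\gamma/2}N^{\gamma^2/8}B(\gamma).
\end{equation}
By \eqref{eq:PsiQ}, $q(\gamma)e^{\fg_R(\bu,\gamma,0)}=B(\gamma)$. In particular $|q|$ is bounded below on our set of exponents.

Consider a centred group whose points are at mutual distances at least $D$, with $D$ large. If it is of edge type, assume also that $\re x_j\le-D$ for all $j$. We claim that
\[
Q(\star,\gamma,x)=\prod_jq(\gamma_j)+\OO(D^{-c}).
\]
This is trivial for complexity one. Otherwise $X\ge D$, and we use \eqref{eq:csplit}. In that splitting, distances are preserved, and the unit circle deviates from its tangent by $\OO(X^2/\sqrt N)=\oo(1)$ in microscopic units. So $J_0$ is empty, and the new groups satisfy the hypothesis with $D/2$. The claim follows by induction on the complexity.

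Now group $\zeta_1,\dots,\zeta_m$ by Lemma \ref{lem:pigeon}. Each group satisfies the hypothesis of the claim with $D=\fd/C$. Since $\fd\le C\sqrt N$, \eqref{eq:complex} gives
\[
Q_N=\prod_jq(\gamma_j)\,\big(1+\OO(\fd^{-c})\big).
\]
It remains to evaluate \eqref{eq:exact} for $r=R$. For $\fd_0$ large, the discs ${\rm B}(\zeta_j,R\ell_j)$ are disjoint and lie in $S$. By harmonicity, $\langle T\rangle_{jk}=\fs-\log|\zeta_j-\zeta_k|$ for $j\ne k$. The other terms are those of a bulk group consisting of $\zeta_j$ alone, up to $\OO(N^{-c})$, because $\ell_j=\ell_{\zeta_j}(1+\OO(N^{-1/4}))$. Hence, up to a factor $1+\OO(N^{-c})$, $e^{\GG(F_R)}$ is the main term of the theorem with each $B(\gamma_j)$ replaced by $e^{\fg_R(\bu,\gamma_j,0)}$. Multiplying by $Q_N$ concludes the proof.
\end{proof}

\section{Convergence to the Painlev\'e IV tau function}\label{sec:edge}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
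For $\re p$ bounded below and $\im p$ bounded, $e^{p^2/4}{\rm D}_\alpha(p)$ grows at most polynomially, locally uniformly in $\alpha$. By Hadamard's inequality, $\tau_\alpha(s)$ is entire in $(\alpha,s)$, where for complex $s$ we integrate over $s+\mathbb R_+$. It tends to $1$ as $s\to+\infty$. The function $\Psi_\ed$ is holomorphic in $\gamma$ by Theorem \ref{thm:main}, and \eqref{eq:PIV} is polynomial in $\tau_\alpha$ and its derivatives after clearing denominators. So it suffices to treat $0<\alpha<1$.

\emph{First step: a Toeplitz determinant.} Let $t=N|\zeta|^2$, and let $\sigma_k$ be the Laurent coefficients of $\sigma(w)=(1+1/w)^\alpha e^{tw}$ in $|w|>1$. We recall from \cite{WW,DS} that
\begin{equation}\label{eq:toep}
\E|\det(G-\zeta)|^{2\alpha}=\E|\det G|^{2\alpha}\,\det(\sigma_{j-k})_{0\le j,k<N}.
\end{equation}
To check this, take $\re\alpha$ large and use Andr\'eief's identity with the bases $(w-\sqrt t)^j$ and $\bar w^k$. After $k$ integrations by parts, the entries are
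\[
\frac{\Gamma(j+\alpha+1)}{\Gamma(j-k+\alpha+1)}\int y^{j-k}|y|^{2\alpha}e^{-|y+\sqrt t|^2}\frac{\rd m(y)}\pi=\Gamma(j+\alpha+1)(-\sqrt t)^{k-j}\sigma_{j-k},
\]
by Kummer's transformation. Then continue analytically in $\alpha$.

Put $P_N(t)=e^{-\alpha t}\det(\sigma_{j-k})$. The Borodin-Okounkov formula \cite{BO}, applied on a circle of radius larger than $1$, gives for all $t\in\C$
\[
P_N(t)=\det(1-K)_{\ell^2(\{N,N+1,\dots\})},\qquad K(i,j)=\sum_{l\ge1}b_{i+l}\,\tilde b_{j+l}.
\]
Here $b_k$ is the coefficient of $w^k$ in $(1+1/w)^\alpha e^{-tw}$, and $\tilde b_k$ is the coefficient of $w^{-k}$ in its reciprocal.

\emph{Second step: the scaling limit.} Let $t=N-s\sqrt N$, with $s$ in a compact subset of $\C$. For $k\ge N$ put $p=(k-t)/\sqrt N$. In Cauchy's formula for $b_k$, take $w=-e^{\xi/\sqrt N}$ with $\re\xi=1$ and $|\im\xi|\le\pi\sqrt N$. For $\tilde b_k$, collapse the contour onto $[-1,0]$ and put $w=-1+r/\sqrt N$. We obtain
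\begin{align*}
(-1)^ke^{-t}N^{\frac{1+\alpha}2}b_k&=\frac1{2\pi\ii}\int\big(\sqrt N(1-e^{-\xi/\sqrt N})\big)^\alpha e^{t(e^{\xi/\sqrt N}-1-\xi/\sqrt N)-p\xi}\,\rd\xi,\\
(-1)^ke^{t}N^{\frac{1-\alpha}2}\tilde b_k&=\frac{\sin\pi\alpha}\pi\int_0^{\sqrt N}r^{-\alpha}e^{tr/\sqrt N}\Big(1-\frac r{\sqrt N}\Big)^{k-1+\alpha}\rd r.
\end{align*}
The integrands are bounded by $Ce^{-\re p-c(\im\xi)^2}$ and $r^{-\alpha}e^{Cr-r^2/4}$ respectively. So the first expression is $\OO(e^{-\re p})$ and the second is $\OO(1)$. Locally uniformly in $p$, they converge to
\[
\frac1{2\pi\ii}\int_{1+\ii\mathbb R}\xi^\alpha e^{\frac{\xi^2}2-p\xi}\rd\xi=\frac{e^{-p^2/4}{\rm D}_\alpha(p)}{\sqrt{2\pi}},\qquad
\frac{\sin\pi\alpha}\pi\int_0^\infty r^{-\alpha}e^{-pr-\frac{r^2}2}\rd r=\frac{e^{p^2/4}{\rm D}_{\alpha-1}(p)}{\Gamma(\alpha)}.
\]
Hence $(-1)^{i+j}\sqrt NK(i,j)$ converges to $K_\alpha(p,q)$, where $p=(i-t)/\sqrt N$ and $q=(j-t)/\sqrt N$, and it is $\OO(e^{-\re p})$. Hadamard's inequality and dominated convergence in the Fredholm series give
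\[
P_N(N-s\sqrt N)\to\tau_\alpha(s),\qquad\text{locally uniformly in }s\in\C.
\]
For $\zeta=1+x/\sqrt N$ we have $s\to-2\re x$ and $\frac N2(|\zeta|^2-1)-NU(\zeta)\to(\re x)_+^2$. The formula for $\Psi_\ed$ now follows from \eqref{eq:toep} and \eqref{eq:kostlan}.

\emph{Third step: the equation.} We follow the confluence suggested in \cite{DS}. For $\alpha\in\mathbb N$, $P_N(t)$ is the probability that the $\alpha\times\alpha$ Laguerre ensemble with weight $\lambda^Ne^{-\lambda}$ has no eigenvalue in $(0,t)$ \cite{FR,DS}. By \cite{TW}, $y=tP_N'/P_N$ then satisfies
\[
(ty'')^2=y^2+2(2\alpha+N-t)yy'+4y(y')^2-4t(y')^3+\big((N-t)^2-4\alpha t\big)(y')^2.
\]
We have $P_N(0)=1$, and the Taylor coefficients of $P_N$ are polynomials in $\alpha$. So this equation holds for every $\alpha$. Away from the zeros of $\tau_\alpha$, the second step gives $y/\sqrt N\to-h$, $y'\to h'$ and $\sqrt Ny''\to-h''$. Dividing the equation by $N$ yields \eqref{eq:PIV}.
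\end{proof}

\appendix

\section{Kernel estimates}

\subsection{Pointwise bounds}

Let $z$ lie in a fixed bounded set, let $g$ be real and locally integrable, and let $W$ be holomorphic on ${\rm B}(z,\ell)$. The function $\log|W|$ is subharmonic, and $NV^\flat(z)=NV(z)+\OO(1)$. Jensen's inequality therefore gives
\begin{equation}\label{eq:rho}
|W(z)|^2e^{g^\flat(z)-NV(z)}\le CN\int_{{\rm B}(z,\ell)}|W|^2e^{g-NV}\rd m,\qquad\text{hence}\quad\rho_g\le CNe^{g-g^\flat}.
\end{equation}
Suppose also that $g^\flat\ge-C\log N$ on $S$. For $p\in\PP$, the function $\log|p|^2-N\check V$ is subharmonic off $S$ and tends to $-\infty$ at infinity. By \eqref{eq:rho} and the maximum principle, on all of $\C$,
\begin{equation}\label{eq:ext}
|p|^2e^{-N\check V}\le N^C\|p\|_g^2,\qquad\text{hence}\quad\rho_g\le N^Ce^{g-N(V-\check V)}.
\end{equation}

\subsection{Approximation by polynomials}

We use H\"ormander's theorem in the following form \cite{Hor}, \cite[Section 4]{AHM10}. Let $\psi\in\mathscr C^{1,1}_{\rm loc}(\C)$, with $\Delta\psi$ locally bounded below by positive constants, and let $k$ be bounded with compact support. Then $\bar\partial u=k$ has a solution with $\int|u|^2e^{-\psi}\rd m\le4\int|k|^2e^{-\psi}(\Delta\psi)^{-1}\rd m$.

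\begin{lemma}\label{lem:hor}
There are $\eta_0,C_0>0$, depending only on $V$, such that the following holds for $\eta_0$-slow $g$ and large $N$.
\begin{enumerate}
\item[(i)] Let $W$ be locally Lipschitz and $\OO(|z|^{N-1})$ at infinity, with $\bar\partial W$ supported in $\{d\le1\}$. Then some $q\in\PP$ satisfies
\[
\|W-q\|_g^2\le\frac{C_0}N\int_S|\bar\partial W|^2e^{g-NV}\rd m+N^C\int_{\C\setminus S}|\bar\partial W|^2e^{-N\check V}\rd m.
\]
\item[(ii)] Every $p\in\PP$ satisfies $\int(d/\ell)|p|^2e^{g-NV}\rd m\le C_0\|p\|_g^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|g-g^S|\le2\eta_0d/\ell$, and $g$ has logarithmic growth. The lower bounds following \eqref{eq:obst} therefore give, for large $N$,
\begin{equation}\label{eq:absorb}
|g-g^S|+\log(1+|z|^2)\le C_1+\tfrac N2(V-\check V),
\end{equation}
where $C_1$ depends only on $V$.

(i) The function $g_1=g^S*\varphi_\ell$ is within $\eta_0$ of $g^S$ and is harmonic where $d>\ell$. It satisfies $|\Delta g_1|\le C_2\eta_0N$ with $C_2$ absolute. Let $\tilde d$ be the signed distance to $\partial S$, positive outside $S$. Let $\vartheta(t)=\frac12(1-t)_+^2$ for $t\ge0$, and $\vartheta(t)=1-\frac12(1+t)_+^2$ for $t\le0$. The Laplacian of $\vartheta(\tilde d/\ell)$ is at least $N/2$ where $0<\tilde d<\ell$, is at least $-2N$ where $-\ell<\tilde d<0$, and vanishes elsewhere. Put
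\[
\psi=N\check V-g_1+2C_2\eta_0\,\vartheta(\tilde d/\ell)+\log(1+|z|^2).
\]
For $\eta_0$ small, $\Delta\psi\ge cN$ on $S$ and $\Delta\psi\ge4(1+|z|^2)^{-2}$ almost everywhere. On $S$ we have $\psi=NV-g+\OO(1)$. On $\C$ we have $\psi\le NV-g+\OO(1)$, by \eqref{eq:absorb}.

Let $u$ be H\"ormander's solution of $\bar\partial u=\bar\partial W$. The entire function $q=W-u$ lies in $L^2(e^{-\psi})$, and $\psi=(2N+2)\log|z|+\OO(1)$ at infinity. Hence $q\in\PP$, and H\"ormander's bound gives (i).

(ii) The function $k=|p|^2e^{g^S-N\check V}$ is subharmonic off $S$ and vanishes at infinity. So the mean of $k\circ\Phi^{-1}$ over the circle of radius $t$ decreases in $t$. On $\{1<|\Phi|<1+\ell\}$ we have $k\le C|p|^2e^{g-NV}$. Therefore these means are at most $C\|p\|_g^2/\ell$ for $t\ge1+\ell$. By \eqref{eq:absorb}, $|p|^2e^{g-NV}\le Cke^{-N(V-\check V)/2}$ off $S$. Integrate over $t$, using $d\asymp|\Phi|-1$ and the lower bounds following \eqref{eq:obst}.
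\end{proof}

\subsection{Local comparison}

Consider two ensembles $(V,N)$ and $(V',N')$ with $N\le N'\le2N$, and let $\Lambda=N^\nu$ with $0<\nu\le1/20$ fixed. Take points $a,a'$ of the respective droplets. Assume that both lie on the boundaries, or that both lie at least $2\Lambda^3$ microscopic units away from them. We identify neighbourhoods of $a$ and $a'$ through the microscopic coordinate $x$.

\begin{proposition}\label{prop:comp}
Let $g=g_0+w$ and $g'=g_0'+w'$, where $g_0,g_0'$ are slow and $|w|,|w'|\le b\log N$. Assume that $g-g'$ oscillates by at most $1/\Lambda$ on $\{|x|\le\Lambda^3\}$. Then the rescaled one-point functions $\varrho=\ell_a^2\rho_g$ and $\varrho'=(\ell'_{a'})^2\rho'_{g'}$ satisfy
\[
|\varrho(x)-\varrho'(x)|\le CN^{3b}/\Lambda\qquad\text{for }|x|\le\Lambda/2.
\]
\end{proposition}

\begin{proof}
After adding a constant to $g_0'$, we may assume $|g-g'|\le1/\Lambda$ on $\{|x|\le\Lambda^3\}$. Since $\Lambda^9\ell\le1/\Lambda$, Taylor's formula and \eqref{eq:obst} give on this disc
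\[
NV=|x|^2+2\re Y(x)+\OO(1/\Lambda),\qquad N(V-\check V)=2(\re x)_+^2\,\mathbf 1_{a\in\partial S}+\OO(1/\Lambda),
\]
where $Y$ is a polynomial in $x$. The same holds for $V'$, with a polynomial $Y'$.

Fix $|x_0|\le\Lambda/2$. Choose $p\in\PP$ with $\|p\|_g=1$ which attains the supremum defining $\varrho(x_0)$. Transplant it to the second ensemble as $P=(\ell_a/\ell'_{a'})\,p\,e^{Y'-Y}$. On the disc, the measures $|P|^2e^{g'-N'V'}\rd m$ and $|p|^2e^{g-NV}\rd m$ agree up to a factor $1+\OO(1/\Lambda)$. Moreover $|P|^2e^{-N'\check V'}\le N^C$ there, by \eqref{eq:ext}.

Let $\theta$ be a smooth cutoff with values in $[0,1]$ and $|\nabla_x\theta|\le C/\Lambda$. We take it equal to $1$ on $\{|x|\le\Lambda^3/2,\ \re x\ge-\Lambda\}$ and supported in $\{|x|\le\Lambda^3,\ \re x\ge-2\Lambda\}$. For a large fixed integer $k$, put
\[
W=\theta\,\Xi\,P,\qquad\Xi(x)=(1+x/\Lambda^2)^{-k}.
\]
On the support of $\theta$, the function $\Xi$ is holomorphic and $|\Xi|\le1+C/\Lambda$. Hence $\|W\|_{g'}\le1+C/\Lambda$. Also $\Xi(x_0)=1+\OO(1/\Lambda)$, and $|\Xi|\le C\Lambda^{-k}$ for $|x|\ge\Lambda^3/2$.

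Apply Lemma \ref{lem:hor}(i) with the slow function $g_0'$ to $\bar\partial W=\Xi P\,\bar\partial\theta$. The term from the droplet is at most $CN^b/\Lambda^2$. The part of the disc with $\re x\le-\Lambda$ lies in the droplet. So outside the droplet, $\bar\partial\theta$ is supported in $|x|\ge\Lambda^3/2$, and the exterior term is at most $N^C\Lambda^{-2k}$. This is negligible for $k$ large. We obtain a polynomial $q$ of degree less than $N'$ with
\[
\|W-q\|_{g'}\le CN^b/\Lambda.
\]

The function $W-q$ is holomorphic on $|x|<\Lambda$. By \eqref{eq:rho},
\[
\ell'_{a'}\,|W-q|\,e^{(g'-N'V')/2}\le CN^{2b}/\Lambda\quad\text{at }x_0.
\]
Using $q$ in the supremum defining $\varrho'(x_0)$ gives
\[
\sqrt{\varrho'(x_0)}\ge\frac{(1-C/\Lambda)\sqrt{\varrho(x_0)}-CN^{2b}/\Lambda}{1+CN^b/\Lambda}.
\]
By \eqref{eq:rho}, $\varrho,\varrho'\le CN^{2b}$. Hence $\varrho(x_0)-\varrho'(x_0)\le CN^{3b}/\Lambda$. Exchanging the two ensembles gives the other inequality.
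\end{proof}

\section{Harmonic extensions}

For $\eta\notin\partial S$ and $z\notin S$, comparing boundary values shows that $(\log^\eta)^S(z)=\log|k_\eta(z)|$, where
\[
k_\eta(z)=\frac{z-\eta}{\Phi(z)}\quad(\eta\in S),\qquad k_\eta(z)=\frac{(z-\eta)(\Phi(z)\overline{\Phi(\eta)}-1)}{\Phi(z)(\Phi(z)-\Phi(\eta))}\quad(\eta\notin S).
\]
Both functions are holomorphic and nonvanishing off $S$, including at infinity. Since $|\Phi(z)|\sim e^{-\fs}|z|$, this gives
\begin{equation}\label{eq:Tharm}
T(\xi,\eta)=(\log^\eta)^S(\infty)-(\log^\eta)^S(\xi).
\end{equation}
For smooth $g$, the function $g^S$ is harmonic off $S$, while $\log_\rho^\zeta-(\log_\rho^\zeta)^S$ vanishes on $S$. Green's formula therefore gives
\begin{equation}\label{eq:green}
\int\nabla g^S\cdot\nabla(\log_\rho^\zeta)^S\rd m=\int\nabla g^S\cdot\nabla\log_\rho^\zeta\,\rd m=2\pi\big(g^S(\infty)-(g^S*\varphi_\rho)(\zeta)\big).
\end{equation}
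The map $\Phi$ extends conformally across $\partial S$, and $|u\bar v-1|^2=|u-v|^2+(|u|^2-1)(|v|^2-1)$. Put $\lambda=|\xi-\eta|+\min(d(\xi),d(\eta))$. From \eqref{eq:T}, on bounded sets $T$ is continuous where $\lambda>0$, and
\begin{equation}\label{eq:Tbound}
T=-\log\lambda+\OO(1),\qquad|\nabla T|\le C/\lambda\quad\text{almost everywhere}.
\end{equation}

\begin{lemma}\label{lem:harm}
Let $0<\rho\le1$. Let $g$ be a bump of scale $\rho$, or let $g=\log_\rho^\zeta$ with $|\zeta|\le A$. Then $g$ and $g^S$ are $C/\rho$-Lipschitz. Off $S$, the function $g^S$ has a harmonic conjugate bounded by $C$. The constant $C$ depends only on $S$, $A$ and $\varphi$.
\end{lemma}

\begin{proof}
Let $g$ be a bump. The function $k(\theta)=g(\Phi^{-1}(e^{\ii\theta}))$ is supported in an arc of length $C\rho$, and $|k^{(j)}|\le C\rho^{-j}$ for $j\le2$. Its conjugate function is
\[
\frac1{2\pi}\int_0^\pi\big(k(\theta-s)-k(\theta+s)\big)\cot\frac s2\,\rd s.
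\]
Splitting the integral at $s=\rho$ shows that it is $\OO(1)$. In the same way, the conjugate of $k'$ is $\OO(1/\rho)$. The maximum principle gives both claims.

For the logarithm, write $\log_\rho=\log_{2^p\rho}+\sum_{j<p}(\log_{2^j\rho}-\log_{2^{j+1}\rho})$ with $2^p\rho\in(1/2,1]$. The $j$th difference is a bounded multiple of a bump of scale $2^{j+1}\rho$. After a fixed cutoff, the first term is a sum of boundedly many bumps of scale $1$. Summing gives the Lipschitz bound.

For the conjugate, note that $\log_\rho^\zeta$ is an average of functions $\log^\eta$. It thus suffices to bound the oscillation of $\arg k_\eta$ uniformly in $\eta$. Along a smooth closed curve, the total variation of $\arg(z-\eta)$ is bounded uniformly over points $\eta$ off the curve. Applying this to $\partial S$ and to the unit circle bounds the oscillation of $\arg k_\eta$ on $\partial S$. The maximum principle extends the bound to $\C\setminus S$.
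\end{proof}

\end{document}
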